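# No-slip thin films do not rupture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that positive solutions of the one-dimensional thin-film equation $h_t+(h^nh_{xxx})_x=0$ remain positive for all time when $n\ge 17/6$. This includes the no-slip case $n=3$. The best previous threshold was $n\ge7/2$. The proof rests on a new, nonlocal Lyapunov functional with the scaling of $\int h_x^4$. We also obtain global positive classical solutions, for arbitrary positive data, of the equation for a film on a rotating cylinder. For data with dry regions, we show that in the limit of a vanishing precursor film the wetted region does not move relative to the substrate.

## 1. Introduction

Let $\mathbb T$ be a circle of any length. Unmarked integrals are over $\mathbb T$. We study
$$h_t+(h^nh_{xxx})_x=0\tag{1}$$
and
$$h_t+\big(h^3(a_0h_{xxx}+a_1h_x+a_2w'(x))\big)_x+a_3h_x=0,\tag{2}$$
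where $a_0>0$, $a_1,a_2,a_3\in\mathbb R$ and $w\in C^{2+\gamma}(\mathbb T)$ with $0<\gamma<1$. The exponent $3$ comes from the no-slip condition. Equation (2), studied by Chugunova, Pugh and Taranets [CPT], contains Pukhnachov's model of a film on a rotating cylinder.

These equations have no maximum principle. A basic question is whether a positive film can *rupture*, that is, reach height zero in finite time.

### Previous results

Bernis and Friedman [BF] excluded rupture for (1) when $n\ge4$. Bertozzi, Brenner, Dupont and Kadanoff [BBDK] lowered the threshold to $n\ge7/2$; see also [BBD, BP]. The argument combines two dissipated quantities. The energy $\int h_x^2$ gives a $C^{1/2}$ bound. The entropy $\int h^{3/2-n}$ is infinite for a $C^{1/2}$ function with a zero when $n\ge7/2$.

This has remained the best threshold for general data; see the recent account by Hilder and Jansen [HJ], who prove that rupture does occur for $0<n<1$. Laugesen [L] found further dissipated energies $\int h^{-p}h_x^2$ for $1/2<n<3$. For (2), [CPT] construct global nonnegative weak solutions when $\int 1/h_0<\infty$. For positive data they prove positivity at almost every time.

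A companion question is the no-slip paradox: for $n=3$, contact lines should not move. Constancy of the support is known for $n\ge4$ [BBD]. For $n=3$, Knüpfer and Velázquez [KV] state it as a conjecture and prove it under assumptions on the solution near the contact line.

### New results

For positive $h$ define
$$F(h)=\sup_{u\in H^1(\mathbb T)}G(h,u),\qquad G(h,u)=\int\Big[5h_x^2u^2-2(hu_x-h_xu)^2-\tfrac12u^4\Big]dx.\tag{3}$$
Without the middle term, the supremum would be $\frac{25}2\int h_x^4$. Hence
$$0\le F(h)\le\tfrac{25}{2}\int h_x^4.\tag{4}$$
A *classical* solution means one of class $C^{4,1}_{x,t}$.

**Theorem A (Lyapunov functional).** If $14/5\le n\le7/2$, then $F$ is nonincreasing along every positive classical solution of (1).

**Theorem B (no rupture).** Let $17/6\le n\le 7/2$ and let $h_0\in C^{4+\gamma}(\mathbb T)$ be positive. Then (1) has a unique global positive classical solution with data $h_0$. For all $t\ge0$,
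$$\frac{\max_x h(x,t)}{\min_x h(x,t)}\le\exp\Big(\|h_0'\|_{L^4}\,\|1/h_0\|_{L^{4/3}}\Big).\tag{5}$$

Together with the known results, this excludes rupture for every $n\ge17/6$.

**Theorem C (rotating cylinder).** For every positive $h_0\in C^{4+\gamma}(\mathbb T)$, equation (2) has a unique global positive classical solution.

The weak solutions of [BF] and [CPT] are continuous, and they are classical where $h>0$ and $t>0$. If the data are positive and only in $H^1$, our estimates therefore apply from a small positive time onward. So, in the setting of Theorems B and C, every such weak solution is positive and classical for all $t>0$.

**Theorem D (the wetted region does not move).** Let $0\le h_0\in W^{1,4}(\mathbb T)$. Choose smooth data $h_0^\delta$, bounded in $W^{1,4}$, with $h_0+\delta\le h_0^\delta\le h_0+2\delta$. Let $h^\delta$ be the solutions of (2) given by Theorem C. As $\delta\to0$, a subsequence converges locally uniformly to a weak solution $h$. Every such limit satisfies, for all $t\ge0$,
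$$\{h_0>0\}+a_3t\ \subset\ \{h(\cdot,t)>0\}\ \subset\ \operatorname{supp}h_0+a_3t.$$
In particular, for (1) with $n=3$ the support of $h$ is constant.

We do not claim that $17/6$ is optimal. Theorem D concerns limits of positive solutions; it does not settle the conjecture of [KV] for arbitrary solutions of finite dissipation.

### Method and standard tools

The maximizer $u$ in (3) solves a second-order equation, which yields a pointwise bound (Lemma 2). Given that bound, the dissipation of $F$ is a nonnegative polynomial plus an exact derivative (Lemma 4). Defining a monotone quantity through an auxiliary ground state is in the spirit of Perelman's functionals [P]. Treating integration by parts as a polynomial positivity problem follows [L] and Jüngel and Matthes [JM].

We use the following standard parabolic theory ([E]; see [BF, §§2–4] and [CPT, §3]).

**(S)** For positive $h_0\in C^{4+\gamma}$, each of (1) and (2) has a unique maximal positive classical solution on an interval $[0,T^*)$. It conserves $\int h$. On bounded time intervals, bounds on $\sup_t\|h\|_{H^1}$ and on the space-time $L^2$ norm of the flux give a bound in $C^{1/2,1/8}_{x,t}$. These bounds together with a positive lower bound for $h$ allow the solution to be continued.

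## 2. The maximizer

Fix a positive $h\in C^3(\mathbb T)$ and put
$$\Delta=h_x^2-2hh_{xx},\qquad\text{so that}\quad \Delta_x=-2hh_{xxx}.$$
Expanding the square in (3) and integrating by parts gives
$$G(h,u)=\int\Big[\Delta\, u^2-2h^2u_x^2-\tfrac12u^4\Big].\tag{6}$$

**Lemma 1.** The supremum in (3) is attained, and $F$ is continuous on positive functions in the $C^2$ topology. If $h$ is constant, then $F(h)=0$. Otherwise there is a positive maximizer $u\in C^3$, and
$$2(h^2u_x)_x+\Delta\, u=u^3,\qquad F(h)=\tfrac12\int u^4.\tag{7}$$

*Proof.* By (6), $G(h,u)\ge0$ implies
$$2\int h^2u_x^2+\tfrac14\int u^4\le\int\Delta^2.$$
So the supremum can be restricted to a ball in $H^1$, locally uniformly in $h$. This gives continuity of $F$, and the direct method gives a maximizer. Replacing $u$ by $|u|$, we may take $u\ge0$.

The first identity in (7) is the Euler–Lagrange equation, and it gives $u\in C^3$. Multiplying it by $u$ and integrating gives the second.

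If $h$ is constant, then $\Delta=0$ and $F(h)=0$. Otherwise a small constant test function shows that $F(h)>0$, so $u\not\equiv0$. A zero of $u$ would be a double zero, which uniqueness for the ODE (7) excludes. ∎

Now let $h$ be nonconstant and let $u$ be a positive maximizer. Write $D=h\,\partial_x$ and
$$p=h_x,\quad b=\frac{hu_x}{u},\quad y=p-b,\quad \lambda=u^2,\quad A=\frac{\lambda-\Delta}{2},\quad V=h^2h_{xxx}.$$
Equation (7) says that $A=(h^2u_x)_x/u=Db+pb+b^2$. The definition of $\Delta$ gives $Dp=hh_{xx}=\frac12(p^2-\lambda)+A$. Therefore
$$\begin{aligned}
D\lambda&=2b\lambda,& DA&=V+b\lambda,\\
Db&=A-yb-2b^2,\qquad& Dy&=\tfrac12(y^2-\lambda)+2yb+\tfrac52b^2.
\end{aligned}\tag{8}$$

**Lemma 2.** The function $\mu:=\lambda-\frac45y^2$ is nonnegative. Moreover, $\int u^2h_x^2\le\frac75F(h)$.

*Proof.* At a maximum or minimum of $y/u$ we have $Dy=by$. By (8), at such a point
$$\lambda=y^2+2yb+5b^2=\tfrac45y^2+5\big(b+\tfrac15y\big)^2.$$
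Thus $(y/u)^2\le\frac54$ at both extrema, and hence everywhere.

Since $hu_x-h_xu=-yu$, equations (3) and (7) give
$$5\int u^2p^2=\int u^4+2\int u^2y^2\le\tfrac72\int u^4=7F(h).\qquad∎$$

Define
$$S=4bA-2pb^2-\tfrac25b\lambda .$$
We write $\partial_t^-f(t)=\limsup_{s\uparrow t}\frac{f(t)-f(s)}{t-s}$. Recall that a continuous function with $\partial_t^-f\le0$ everywhere is nonincreasing.

**Lemma 3.** Let $h$ be a positive classical solution of $h_t+J_x=0$. At a time when $h$ is nonconstant,
$$\partial_t^-F(h)\le-10\int u^2h^{-2}(V+S)\,J\,dx.\tag{9}$$
At a time when $h$ is constant, $\partial_t^-F(h)\le0$.

*Proof.* The last statement holds because $F\ge0$.

Otherwise, fix a positive maximizer $u$ at time $t$. Then
$$F(h(t))-F(h(s))\le G(h(t),u)-G(h(s),u).$$
For this fixed $u$,
$$G(h,u)=\tfrac12\int h\,Eh-\tfrac12\int u^4,\qquad Eh:=-6(u^2h_x)_x-\big(2(u^2)_{xx}+4u_x^2\big)h.$$
The operator $E$ is symmetric, so
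$$G(h(t),u)-G(h(s),u)=\tfrac12\int\big(h(t)-h(s)\big)\,E\big(h(t)+h(s)\big).$$
It follows that $\partial_t^-F\le\int h_t\,Eh=\int J\,(Eh)_x$.

Using $h^2u_{xx}/u=A-2pb$ and $hh_{xx}=\frac12(p^2-\lambda)+A$, we find
$$h\,Eh=\lambda W,\qquad W=3\lambda-10A-3p^2-4pb-8b^2.$$
Hence $h^2(Eh)_x=\lambda\,[DW+(2b-p)W]$. The differentiation rules above give
$$\begin{aligned}
DW&=-10V+(3p-2b)\lambda-(10p+20b)A-3p^3+2p^2b+20pb^2+16b^3,\\
(2b-p)W&=(6b-3p)\lambda+(10p-20b)A+3p^3-2p^2b-16b^3.
\end{aligned}$$
The sum is $-10V+4b\lambda-40bA+20pb^2=-10(V+S)$. ∎

## 3. The dissipation inequality

**Lemma 4.** There is an absolute constant $c_0>0$ such that, for every positive nonconstant $h\in C^3(\mathbb T)$ and every $m\in[-\frac15,\frac12]$,
$$\int u^2h^{m-1}\,V(V+S)\,dx\ \ge\ c_0\int u^2h^{m-1}(V+S)^2\,dx.$$

*Proof.* All decimals in the identities below are exact.

**Step 1: adding an exact derivative.** Let $\mathcal L=D+2b$. For any $C^1$ function $\varphi$,
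$$(u^2h^m\varphi)_x=u^2h^{m-1}(\mathcal L\varphi+mp\varphi).$$
We choose
$$\varphi=0.6\,yA^2+1.4\,Ab\lambda+Ab^2y+2Ab^3-0.5\,b^2y\mu+0.5\,b^4y-0.5\,b^5 .$$
It suffices to prove the pointwise inequality
$$P_m:=V(V+S)+\mathcal L\varphi+m(y+b)\varphi\ \ge\ c_0(V+S)^2.\tag{10}$$
Since $P_m$ is affine in $m$, it is enough to treat $m=-\frac15$ and $m=\frac12$.

**Step 2: computing $P_m$.** From (8),
$$D\mu=(2b+0.8y)\mu-4y(b+0.2y)^2,$$
and
$$\begin{aligned}
\mathcal L(yA^2)&=2yAV+A^2(0.5y^2-0.5\lambda+4yb+2.5b^2)+2Ayb\lambda,\\
\mathcal L(Ab\lambda)&=b\lambda V+\lambda(A^2-Ayb+2Ab^2+b^2\lambda),\\
\mathcal L(Ab^2y)&=b^2yV+2A^2yb+Ab^2(2.5b^2-1.5y^2-0.5\lambda)+b^3y\lambda,\\
\mathcal L(Ab^3)&=b^3V+3A^2b^2-3Ab^3y-4Ab^4+b^4\lambda,\\
\mathcal L(b^2y\mu)&=2Aby\mu+b^2\mu(2.5b^2+2yb-1.1y^2-0.5\mu)-4b^2y^2(b+0.2y)^2,\\
\mathcal L(b^4y)&=4Ab^3y+b^4(2.5b^2-4yb-3.5y^2-0.5\lambda),\\
\mathcal L(b^5)&=5Ab^4-5b^5y-8b^6.
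\end{aligned}$$
The terms of $P_m$ containing $V$ are $V^2+2BV$, where
$$B=(2b+0.6y)A+0.5\,b(\lambda-yb).$$
Completing the square and substituting $\lambda=\mu+0.8y^2$ gives
$$P_m=(V+B)^2+\big(MA^2+NAb+Kb^2\big)+\mu R+1.4\,\mu^2b^2,\tag{11}$$
where
$$\begin{aligned}
M&=(0.82+0.6m)y^2+(2+0.6m)yb+3.5b^2,\\
N&=(1.12m-0.64)y^3+(2.12m-0.66)y^2b+(3m-2)yb^2+(2m-8)b^3,\\
K&=0.816y^4+2y^3b+(1.4+0.5m)y^2b^2+0.5yb^3+(5.25-0.5m)b^4,\\
R&=1.1A^2+(1.4m-1.8)Ayb+(1.4m+0.3)Ab^2\\
&\qquad+(2.39-0.5m)y^2b^2+(0.5-0.5m)yb^3+0.5b^4.
\end{aligned}$$

**Step 3: positivity of $R$.** As a quadratic form in $(A,yb,b^2)$, $R$ has the matrices
$$\begin{pmatrix}1.1&-1.04&0.01\\-1.04&2.49&0.3\\0.01&0.3&0.5\end{pmatrix}\quad(m=-\tfrac15),\qquad
\begin{pmatrix}1.1&-0.55&0.5\\-0.55&2.14&0.125\\0.5&0.125&0.5\end{pmatrix}\quad(m=\tfrac12).$$
The first is strictly diagonally dominant. The second has leading principal minors $1.1$, $2.0515$ and $0.4048125$. Both are positive definite.

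**Step 4: positivity of $M$ and $4MK-N^2$.** In order of decreasing powers of $y$, the coefficients are:

| | $m=-1/5$ | $m=1/2$ |
|---|---|---|
| $M$ | $0.7,\ 1.88,\ 3.5$ | $1.12,\ 2.3,\ 3.5$ |
| $N$ | $-0.864,\ -1.084,\ -2.6,\ -8.4$ | $-0.08,\ 0.4,\ -0.5,\ -7$ |
| $K$ | $0.816,\ 2,\ 1.3,\ 0.5,\ 5.35$ | $0.816,\ 2,\ 1.65,\ 0.5,\ 5$ |

In both cases $M$ is positive definite. For $m=-\frac15$,
$$\begin{aligned}4MK-N^2={}&y^4\,(1.538304y^2+9.863168yb+16b^2)\\&+y^2b^2\,(8.436144y^2+19.024yb+11b^2)\\&+b^4\,(0.9688y^2+3.552yb+4.34b^2).\end{aligned}$$
For $m=\frac12$,
$$\begin{aligned}4MK-N^2={}&y^4\,(3.64928y^2+16.5312yb+19b^2)\\&+y^2b^2\,(17.976y^2+44.7yb+29b^2)\\&+b^4\,(26.45y^2+46yb+21b^2).\end{aligned}$$
The discriminants of these six quadratic forms are less than $-1,-9,-4,-4,-87,-105$, respectively. So $4MK-N^2>0$ whenever $(y,b)\ne(0,0)$.

**Step 5: conclusion.** Put $r^2=y^2+b^2$. By Steps 3 and 4, homogeneity, and compactness of the unit circle, there is $c>0$ with
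$$MA^2+NAb+Kb^2\ge c\,(r^2A^2+r^4b^2),\qquad R\ge c\,(A^2+r^2b^2).$$
Lemma 2 gives $\mu\ge0$. With $\rho^2=r^2+\mu$, identity (11) therefore yields
$$P_m\ge(V+B)^2+c'(\rho^2A^2+\rho^4b^2)$$
for some $c'>0$. Finally, $|S|+|B|\le C(\rho|A|+\rho^2|b|)$. This proves (10). ∎

**Proof of Theorem A.** For (1) the flux is $J=h^{n-2}V$. Lemma 3 and Lemma 4 with $m=n-3$ give
$$\partial_t^-F\le-10\int u^2h^{n-4}\,V(V+S)\le0$$
whenever $h$ is nonconstant. At other times $\partial_t^-F\le0$ by Lemma 3. Since $t\mapsto F(h(t))$ is continuous by Lemma 1, it is nonincreasing. ∎

## 4. Proof of Theorem B

We first recall the entropy estimate of [BBDK, BBD, BP]. For $\alpha\in\mathbb R$, direct differentiation gives
$$h^\alpha h_xh_{xxx}=\Big(h^\alpha h_xh_{xx}-\tfrac16h^{\alpha-1}h_x^3\Big)_x-h^{\alpha-2}Q_\alpha(hh_{xx},h_x^2),\tag{12}$$
where
$$Q_\alpha(\xi,\eta)=\xi^2+(\alpha-\tfrac12)\xi\eta+\tfrac{1-\alpha}6\eta^2.$$
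The discriminant of $Q_\alpha$ is $(\alpha+\frac12)(\alpha-\frac56)$. So $Q_\alpha\ge0$ for $\alpha\in[-\frac12,\frac56]$, and $Q_\alpha$ is positive definite in the interior of this interval.

Let $h$ be the maximal solution from (S), and put
$$H=\int h^{-4/3},\qquad X=\int h^{-2/3}h_x^2.$$
For $17/6\le n\le7/2$ we have $\alpha=n-\frac{10}3\in[-\frac12,\frac16]$. Hence
$$\frac{dH}{dt}=\frac{28}9\int h^{\alpha}h_xh_{xxx}\le0 .$$

Next, test (3) with $u=\tau h^{-1/3}$, where $\tau$ is a constant. Then $hu_x-h_xu=-\frac43h_xu$, so
$$F(h)\ge\tfrac{13}9\tau^2X-\tfrac12\tau^4H.$$
Optimizing in $\tau$ and using Theorem A and (4) gives
$$X\le\tfrac9{13}(2F(h)H)^{1/2}\le\tfrac{45}{13}\|h_0'\|_{L^4}^2H^{1/2}.$$
By the Cauchy–Schwarz inequality,
$$\log\frac{\max h}{\min h}\le\frac12\int\frac{|h_x|}h\le\frac12(XH)^{1/2}\le\sqrt{\tfrac{45}{52}}\;\|h_0'\|_{L^4}\,H(0)^{3/4}.$$
This proves (5) on $[0,T^*)$.

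The mean of $h$ is conserved, so (5) bounds $h$ above and away from zero, uniformly in time. The identity $\frac{d}{dt}\int h_x^2=-2\int h^nh_{xxx}^2$ bounds the $H^1$ norm and the flux. By (S), $T^*=\infty$. ∎

## 5. Proof of Theorem C

Replace $h(x,t)$ by $h(x+a_3t/a_0,\,t/a_0)$. Equation (2) becomes
$$h_t+J_x=0,\qquad J=h^3(h_{xxx}+ah_x+g_x),\tag{13}$$
where $a=a_1/a_0$ and $g(x,t)=(a_2/a_0)\,w(x+a_3t/a_0)$. The functions $g,g_x,g_t$ are bounded.

Fix $T<\infty$. All estimates below hold for $t<\min(T,T^*)$. Constants may depend on $T$, the equation, fixed exponents and cutoffs, and an upper bound for $\|h_0\|_{W^{1,4}}$. They do not depend on $\min h_0$. We include a cutoff for use in Section 6.

**Energy.** As in [CPT],
$$\frac d{dt}\int\Big(\tfrac12h_x^2-\tfrac a2h^2-gh\Big)=-\int\frac{J^2}{h^3}-\int g_th.$$
Conservation of mass gives $\int h^2\le C\|h\|_\infty\le C(1+\|h_x\|_2)$. Hence
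$$\sup_t\|h\|_{H^1}+\iint\frac{J^2}{h^3}+\iint h^3h_{xxx}^2\le C.\tag{14}$$
In particular, $h\le C$.

**The functional $F$.** Apply Lemma 3, Lemma 4 with $m=0$, Young's inequality and Lemma 2:
$$\begin{aligned}
\partial_t^-F&\le-10c_0\int u^2h^{-1}(V+S)^2+10\int u^2h\,|V+S|\,|ah_x+g_x|\\
&\le C\int u^2h^3(1+h_x^2)\le C(1+F).
\end{aligned}$$
In the last step we also used $\int u^2\le\frac12|\mathbb T|+F$, which follows from (7). So $e^{-Ct}(1+F)$ is nonincreasing, and (4) gives
$$F(h(t))\le C.\tag{15}$$

**Local entropy.** Let $\zeta$ be smooth with $0\le\zeta\le1$. Let $1<s<\frac32$ and $\alpha=1-s$. Then
$$\frac d{dt}\int\zeta^4h^{-s}=s\int(h_{xxx}+ah_x+g_x)\Big[(s+1)\zeta^4h^\alpha h_x-(\zeta^4)_xh^{\alpha+1}\Big].$$
Apply (12) to the term $\zeta^4h^\alpha h_xh_{xxx}$, and integrate the term $(\zeta^4)_xh^{\alpha+1}h_{xxx}$ by parts once. Put
$$z=\zeta\,\big(|h_{xx}|/h+h_x^2/h^2\big)^{1/2}.$$
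Since $Q_\alpha$ is positive definite, we obtain
$$\frac d{dt}\int\zeta^4h^{-s}\le\int\Big[h^{\alpha+2}\big(-cz^4+C(z+z^2+z^3)\big)+Ch^{\alpha+1}(1+z)\Big].$$
By Young's inequality, the right side is at most $C\int(h^{\alpha+2}+h^{\alpha+1}+h^{\alpha+2/3})$. All three exponents are positive and $h\le C$. Thus
$$\int\zeta^4h^{-s}\le\int\zeta^4h_0^{-s}+C.\tag{16}$$

**Lower bound.** Test (3) with $u=\zeta h^{-1/3}$ and use
$$2\big(h\zeta_x-\tfrac43\zeta h_x\big)^2\le4\zeta^2h_x^2+18h^2\zeta_x^2.$$
Together with (15), this gives
$$\int\zeta^2h^{-2/3}h_x^2\le C+\tfrac12\int\zeta^4h^{-4/3}.\tag{17}$$
Suppose that $\zeta=1$ on $I$, where $I$ is an arc or all of $\mathbb T$. Then (16), (17) and Cauchy–Schwarz bound both $\int_Ih^{-4/3}$ and $\int_I|(\log h)_x|$. The first bound keeps $\max_Ih$ away from zero, and the second controls $\max_Ih/\min_Ih$. Therefore
$$h\ge c>0\quad\text{on }I,\tag{18}$$
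where $c$ depends additionally only on $|I|$ and an upper bound for $\int\zeta^4h_0^{-4/3}$.

Take $\zeta\equiv1$. Then (14), (18) and (S) show that $T^*>T$. As $T$ was arbitrary, Theorem C follows. ∎

## 6. Proof of Theorem D

We work in the frame (13) on a fixed interval $[0,T]$. We must show that
$$\{h_0>0\}\subset\{h(\cdot,t)>0\}\subset\operatorname{supp}h_0.$$

The bounds (14) and (15) are uniform in $\delta$. By (S) and the Arzelà–Ascoli theorem, a subsequence of $h^\delta$ converges uniformly. The limit is a weak solution by the usual argument [BF, §3]. Where $h>0$, interior parabolic estimates give convergence of the flux. On $\{h=0\}$, the flux tends to zero in $L^2$ by (14). Thus $h_t+J_x=0$ in distributions, with $J$ given by (13) on $\{h>0\}$ and $J=0$ elsewhere.

Suppose $h_0(x_0)>0$. Choose $\zeta$ equal to $1$ near $x_0$ and supported in $\{h_0>0\}$. Then (18) holds near $x_0$ uniformly in $\delta$. This proves the first inclusion.

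For the second inclusion, let $I$ be a closed arc of positive length on which $h_0=0$. Put $\ell=\log(1/\delta)$. It suffices to prove that, for small $\delta$,
$$\sup_{t\le T}\int_Ih^\delta(x,t)\,dx\le C\ell^{-2/5}.\tag{19}$$
Logarithmically slow spreading is familiar from the small-slip problem [GO, DM]. From now on we write $h$ for $h^\delta$.

**Step 1: a polynomial lower bound.** With $\zeta\equiv1$, estimates (16) and (17) give
$$\int h^{-7/5}\le C\delta^{-7/5},\qquad \int h^{-2/3}h_x^2\le C\delta^{-4/3}.$$
By Cauchy–Schwarz, $\int|(h^{-1/30})_x|\le C\delta^{-41/30}$. Conservation of mass gives $\max h\ge\delta$. Hence $h\ge c\delta^{41}$, and
$$\log(\max h/\min h)\le C\ell.\tag{20}$$

**Step 2: a slope bound.** Let $\theta(t)=\max_x|h_x|$, and suppose $\theta>0$. After a reflection, we may assume $h_x(x_1)=\theta$ at some point $x_1$. Then $h_{xx}(x_1)=0$, so $\Delta(x_1)=\theta^2$.

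Let $x_2$ be the nearest point to the left of $x_1$ with $h_x(x_2)=\theta/2$. There $h_{xx}\ge0$, so $\Delta(x_2)\le\theta^2/4$. On $[x_2,x_1]$ we have $h_x\ge\theta/2$, so (20) gives $\int_{x_2}^{x_1}h^{-1}\le C\ell/\theta$. Therefore
$$\tfrac34\theta^2\le2\int_{x_2}^{x_1}h|h_{xxx}|\le C\Big(\frac\ell\theta\int h^3h_{xxx}^2\Big)^{1/2}.$$
By (14), $\int_0^T\theta^5dt\le C\ell$. Hölder's inequality then gives
$$\int_0^T(1+\theta)\,dt\le C\ell^{1/5}.\tag{21}$$

**Step 3: little mass enters $I$.** Let $x_0$ be the left endpoint of $I$. On $I\times[0,T]$ define
$$\sigma(x,t)=\int_{x_0}^xh(x',t)\,dx'-\int_0^tJ(x_0,t')\,dt'.$$
Then $\sigma_x=h$, $\sigma_t=-J$ and $|\sigma(x,0)|\le2\delta|I|$.

As $k$ ranges over the powers of $2$ in $[\delta^{2/3},\delta^{1/3}]$, the sets $U_k=\{k<|\sigma|<2k\}$ are disjoint. There are at least $c\ell$ of them. By (14), one of them satisfies
$$\iint_{U_k}J^2/h^3\le C/\ell.\tag{22}$$
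Fix this $k$. Choose a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$Y(t)=\int_I\chi(\sigma/k)\,dx,\qquad I_t=\{x\in I:|\sigma(x,t)|\le2k\}.$$
For small $\delta$ we have $Y(0)=|I|$. Since $\sigma_x=h>0$, the set $I_t$ is an interval, with $|I_t|\ge Y(t)$ and $\int_{I_t}h\le4k$.

As long as $Y\ge|I|/2$, we have $\min_{I_t}h\le8k/|I|$. Since $|(h^2)_x|\le2\theta h$, it follows that $h^2\le Ck(1+\theta)$ on $I_t$. Thus
$$\int_{I_t}h^3\le Ck^2(1+\theta).$$
On any initial time interval where $Y\ge|I|/2$, estimates (21) and (22) now give
$$|Y(t)-Y(0)|\le\frac Ck\Big(\iint_{U_k}\frac{J^2}{h^3}\Big)^{1/2}\Big(\int_0^t\!\!\int_{I_{t'}}h^3\,dx\,dt'\Big)^{1/2}\le C\ell^{-1/2}\ell^{1/10}=C\ell^{-2/5}.$$
For small $\delta$ the right side is less than $|I|/4$. By continuity of $Y$, the estimate holds on all of $[0,T]$.

Consequently $|I\setminus I_t|\le C\ell^{-2/5}$, and
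$$\int_Ih\le4k+\|h\|_\infty|I\setminus I_t|\le C\ell^{-2/5}.$$
This proves (19) and Theorem D. ∎
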